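# Pair superfluid phase of bosons on the square lattice: a proof of long-range order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mean-field and cluster mean-field calculations predict a pair superfluid in the square-lattice Bose–Hubbard model with pair hopping and a three-body constraint. We prove that this phase exists in the thermodynamic limit. The proof covers every pair hopping $t_p>U/8$, which is the mean-field threshold, and arbitrary nearest and next-nearest neighbor repulsion. Near both the empty and the doubly filled insulator, and for small nonzero atom hopping, every ground state has long-range order of pairs while atomic correlations decay exponentially. At a distance $\nu$ from the onset, the pair condensate density is of order $\nu\ln(1/\nu)$, whereas mean-field theory gives order $\nu$. Single-atom excitations are gapped and pair excitations are gapless. Reflection positivity is not used.

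## I. Introduction

Bosons in an optical lattice can condense in pairs while the atoms themselves stay incoherent. Such a pair superfluid (PSF) has been proposed for attractive bosons stabilized by three-body loss [1] and for lattices with engineered pair hopping [2]. It appears in quantum Monte Carlo studies of several related models [3–5]. Malakar, Sinha and Sinha [6] mapped the phase diagram of the pair-hopping model on the square lattice by mean-field and cluster mean-field theory. They found that PSF regions open next to the empty and the doubly filled Mott insulators (MI-0 and MI-2) once $t_p>U/8$. Neither approximation can decide whether the order survives long-wavelength fluctuations.

The standard rigorous tool, reflection positivity, gives ground-state condensation of hard-core bosons at half filling [7]. Here it is confined to zero atom hopping and one value of the chemical potential, because atom hopping breaks particle-hole symmetry. Two recent works go beyond this tool. OpenAI [8] proved condensation of the dilute hard-sphere gas in three dimensions. Mishra and Senthilkumar [9] proved order in the strongly coupled fermionic Hubbard model at half filling, starting from a reflection-positive model on finite scales. To our knowledge there is no proof of a PSF with mobile atoms in the present model, nor of condensation in the dilute two-dimensional hard-core lattice gas.

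In this work we prove both. As in Ref. [8], we reconnect world lines along a random route, detour around bad regions, and bound a second moment in which distant parts of two routes cancel. This strategy builds on unpredictable paths [10] and their use for classical spins [11], and it needs three dimensions. Our routes therefore run along imaginary time. The other new steps are an operator-norm bound on the second moment and the control of the marginal collisions of two-dimensional pairs that can dissociate.

Section II fixes the model and the notation. Section III proves pair condensation, Sec. IV treats atomic correlations and excitations, and Sec. V concludes. Two local estimates are proved in the appendices.

## II. Model and method

On an $L\times L$ torus with $n_x\in\{0,1,2\}$, the Hamiltonian of Ref. [6] is

$$
\begin{aligned}
H={}&-t\sum_{\langle xy\rangle}(a_x^\dagger a_y+\text{h.c.})-t_p\sum_{\langle xy\rangle}(a_x^{\dagger2}a_y^2+\text{h.c.})+\sum_x\Big[\frac U2n_x(n_x-1)-\mu n_x\Big]\\
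&+V_1\sum_{\langle xy\rangle}n_xn_y+V_2\sum_{\langle\langle xy\rangle\rangle}n_xn_y .
\end{aligned}\tag{1}
$$

We take $t,V_1,V_2\ge0$ and use units in which $2t_p=1$. A doubly occupied site is a *pair*, annihilated by $b_x=a_x^2/\sqrt2$. A singly occupied site is a *single*. An isolated single costs $-\mu$, and the pair band starts at $-\nu$, where

$$\nu=2\mu-U+8t_p.\tag{2}$$

The mean-field boundary of MI-0 is $\nu=0$. The condition $t_p>U/8$ says that $\mu<0$ on this boundary.

We subtract from $H$ its lowest eigenvalue over all particle numbers, so that $H\ge0$. For $t>0$, the Perron–Frobenius theorem shows that the ground space is spanned by nonnegative, translation-invariant vectors with distinct particle numbers. The same holds for $t=0$ and $\mu<0$, where ground states contain no singles. Our observables conserve particle number, so it suffices to treat one such vector $\psi$.

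### A. World-line representation

Expanding $e^{-sH}$ in the hopping terms gives a positive measure $w$ on trajectories $\omega$ of occupation numbers. Each hop contributes its amplitude, and the diagonal part of $H$ is integrated in the exponent. Pair hops have amplitude 1. The atom hops $(1,0)\leftrightarrow(0,1)$, $(2,1)\leftrightarrow(1,2)$ and $(1,1)\leftrightarrow(2,0)$ have amplitudes $t$, $2t$ and $\sqrt2t$.

For an event or a nonnegative function $F$ on a time interval, let $\mathsf T[F]$ be the matrix $\int F\,dw$, indexed by the initial and final configurations. Then $\|\mathsf T[1]\|=1$, and entrywise bounds imply norm bounds.

A *line* follows one pair through pair hops and through exchanges with singles. It is *intact* on an interval if it exists throughout and takes part in no atom hop. Let $P_x$ be the law of the random walk from $x$ with jump rate 1 in each direction, and let $p_s(x,y)$ be its kernel. On an interval of length $s$ put $m=e^{\nu s}\sum_xP_x$. For an intact line $\lambda$,

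$$w(d(\omega+\lambda))=w(d\omega)\,m(d\lambda)\,e^{-\mathcal U(\lambda,\omega)},\qquad 0\le\mathcal U\le\infty.\tag{3}$$

The interaction $\mathcal U$ vanishes unless $\lambda$ *touches* $\omega$, meaning that at some time it is within distance 1 of an occupied site. Distances are taken in the maximum norm. To *delete* a line means to apply Eq. (3) and drop $e^{-\mathcal U}$.

The map $n_x\to2-n_x$ replaces $\mu$ by

$$\mu'=U+8(V_1+V_2)-\mu\tag{4}$$

and interchanges the amplitudes $t$ and $2t$. This interchange affects none of our estimates, so every result also holds for holes in MI-2, with $\mu'$ in place of $\mu$.

### B. Coarse graining

We fix three absolute constants in this order: $K$ large, $\theta$ small, $\delta$ small. We then take $\nu$ small, $t\le\nu^3$, and $L$ large. Define

$$\ell=\lceil\sqrt{K/\nu}\,\rceil,\qquad M=\ln\ell,\qquad\tau=\delta\ell^2,\qquad P=\lceil2/\delta\rceil.$$

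We choose $\delta$ so that $\nu\tau\le\theta$. Constants $c,C$ may depend on $K$, and $c_\delta,C_\delta$ also on $\theta$ and $\delta$. The symbol $o(1)$ refers to $\nu\to0$ at fixed $U$, uniformly in $L,t,V_1,V_2$. In particular $t\ell^4=o(1)$.

*Slab* $k$ is the time interval $[k\tau,(k+1)\tau]$. We use the disjoint boxes $B_v=\ell v+[0,\ell)^2$ with $|v|\le L/(3\ell)$, and write $B_v^+$ for the $11\ell$-neighborhood of $B_v$. The local limit theorem gives

$$ce^{-8/\delta}\ell^{-2}\le p_\tau(x,y)\le C_\delta\ell^{-2}\qquad(|x-y|\le4\ell).\tag{5}$$

Let $N_v$ count the occupied sites of $B_v$. Put $\chi_v(x)=e^{-\operatorname{dist}(x,B_v)/\ell}$ and $\mathcal N_v=\sum_x\chi_v(x)b_x^\dagger b_x$. The following bound, proved in Appendix A, says that a box holds of order $M$ pairs.

**Lemma 1.** There is a constant $C_1\ge1$ such that, for every set $\mathcal V$ of boxes,

$$H\ge\ell^{-2}\sum_{v\in\mathcal V}(\mathcal N_v-C_1M),\qquad H\ge\ell^{-2}\sum_{v\in\mathcal V}(M-N_v).$$

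## III. Formation of the pair superfluid

**Theorem 1.** There are absolute constants $c_0,C_0>0$ with the following property. For every $U<8t_p$ there is $\nu_0>0$ such that, if $0<\nu<\nu_0$, $0\le t\le\nu^3$, $V_1,V_2\ge0$ and $L\ge L_0(\nu)$, every ground state satisfies

$$c_0\,\nu\ln\frac1\nu\;\le\;\frac1{L^4}\sum_{x,y}\langle b_x^\dagger b_y\rangle\;\le\;\frac1{L^2}\sum_x\langle b_x^\dagger b_x\rangle\;\le\;C_0\,\nu\ln\frac1\nu .\tag{6}$$

Thus a fixed fraction of the pairs is condensed. For $V_1=V_2=0$, the Gutzwiller state of Ref. [6] gives $|\langle b\rangle|^2\simeq\nu/8$, which is too small by a diverging factor. The logarithm is the one expected for a dilute two-dimensional gas [12].

The middle inequality is Cauchy–Schwarz. The last follows from Lemma 1 in the state $\psi$, since $M/\ell^2$ is of order $\nu\ln(1/\nu)$. The rest of this section proves the first.

### A. Insertion of a pair

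**One step.** The *cell* $(k,v)$ is the box $B_v$ during slab $k$. Given $\omega$, let $\mathcal A$ be the set of lines that are intact in this slab and stay in $B_v$. To move an extra pair, the *head*, from $z\in B_v$ to a box $B_{v'}$ with $|v'-v|\le3$, we make the following *trial*.

1. Choose $A\in\mathcal A$ and $z'\in B_{v'}$ uniformly. Let $A$ run from $x$ to $y$.
2. Draw independent random-walk bridges $\alpha:z\to y$ and $\beta:x\to z'$.
3. Replace $A$ by $\alpha$ and $\beta$. The new head is $z'$.

This resembles the swap move of the worm algorithm [13]. The trial *succeeds* if both bridges stay within $10\ell$ of $B_v$ and touch neither each other nor $\omega-A$. The site $z$ is *open* if the success probability is at least $1-\theta$ for every $v'$.

The cell is *good* if the following conditions hold, and *bad* otherwise:

- $M/4\le|\mathcal A|\le2C_1M$;
- $N_v+1\le(1+\theta)|\mathcal A|$ at both ends of the slab;
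- at least $(1-\theta)\ell^2$ sites of $B_v$ are open.

These notions depend only on $\omega$ in $B_v^+$ during the slab. Appendix B proves that bad cells are rare.

**Lemma 2.** There is $\varepsilon=o(1)$ such that, for every set $\mathcal B$ of cells and every time interval extending at least $P$ slabs before and after each of them,

$$\|\mathsf T[\text{all cells of }\mathcal B\text{ are bad}]\|\le\varepsilon^{|\mathcal B|}.$$

**The guide.** By Theorem 1.1(a) of Ref. [10], there is a process on $\mathbb Z$ with steps $\pm1$ whose position $j$ steps ahead, given its past, has point probabilities at most $Cj^{-3/4}$. Let $S_k\in\mathbb Z^2$ consist of two independent copies, with $S_0=0$. Put $J=\lfloor L/(20\ell)\rfloor$ and fix a target $v_*$ with $|v_*|\le J$. The *guide* is

$$\Gamma_k=S_{\min(k,J-k)}+\lfloor kv_*/J\rfloor\quad(0\le k\le J),\qquad\Gamma_{J+1}=v_*.$$

**The route.** We avoid bad cells by Lipschitz percolation [14]. Identify $(k,h)$ with the cell $(k,\Gamma_k+he_1)$, and count heights $h>J$ as good. Let $(h_k)_{0\le k\le J}$ be the smallest nonnegative integer function with $|h_{k+1}-h_k|\le1$ whose graph consists of good cells.

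A *ladder* is a self-avoiding path that starts at height 0 and never returns to it. Its steps are $(k,h)\to(k,h+1)$, allowed only from a bad cell, and $(k,h)\to(k\pm1,h-1)$. By induction along a ladder, it never rises above the graph of $h$. Conversely, the greatest heights reached by ladders form a good Lipschitz graph. Hence $h_k>0$ exactly when a ladder ends in column $k$.

A ladder with $r$ upward steps has $r$ distinct bad cells and fewer than $r$ other steps. At most $C^r$ such paths end in a given column.

Sample $\omega$ on $[0,s_*]$, with $s_*=(J+1)\tau$, from the probability measure $\psi(\omega(0))\,w(d\omega)\,\psi(\omega(s_*))$. This measure extends to longer intervals, so Lemma 2 applies. With probability $1-o(1)$, therefore, $h_k=0$ for all $k\le P$ and all $k\ge J-P$. We keep only this event, on which $h\le J/2$. The *route* is $\gamma_k=\Gamma_k+h_ke_1$, with $\gamma_{J+1}=v_*$.

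**The insertion.** Choose $z_0$ uniformly among the open sites of the first cell. Each choice has probability $p_0\le2\ell^{-2}$. In slab $k$, make a trial from $z_k$ to $B_{\gamma_{k+1}}$. Condition it on success and, if $k<J$, on $z_{k+1}$ being open in the next cell. The conditioning event has probability $q_k\ge1-2\theta$.

The result is a trajectory $\omega'$ with one more pair, and $\omega'(k\tau)=\omega(k\tau)+z_k$. We compare the law of $(\omega',z_0,z_{J+1})$ with the measure

$$\pi=\psi(\omega'(0)-z_0)\,w(d\omega')\,\psi(\omega'(s_*)-z_{J+1}),$$

whose total mass is

$$G(v_*)=\sum_{z\in B_0,\;z'\in B_{v_*}}\langle\psi,b_{z'}e^{-s_*H}b_z^\dagger\psi\rangle .$$

A *history* of $\omega'$ is a choice of route, lines $\alpha_k,\beta_k$ of $\omega'$, and erased lines $A_k$ by which the procedure could have produced it. A history determines $\omega$. Write $m(x,y)=e^{\nu\tau}p_\tau(x,y)$. By Eq. (3), the density of our law with respect to $\pi$ is

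$$\varrho=\mathbb E_\Gamma\sum_{\text{histories}}p_0\prod_{k=0}^JR_k,\qquad R_k=\frac{m(dA_k)\,e^{-\mathcal U(A_k,\omega-A_k)}}{q_k\,\ell^2|\mathcal A_k|\,m(z_k,y_k)\,m(x_k,z_{k+1})}.\tag{7}$$

The sum includes integration over the $A_k$. Since $\int\varrho\,d\pi\ge1/2$, Cauchy–Schwarz gives

$$G(v_*)\ge\Big(4\int\varrho^2d\pi\Big)^{-1}.\tag{8}$$

Let $N,N'\in[M/4,CM]$ be the values of $N_{\gamma_k}$ in $\omega'$ at the two ends of slab $k$. Bounding $q_k$, $|\mathcal A_k|$ and $\mathcal U$, and then integrating over $A_k$, replaces $R_k$ by at most

$$\frac{(1+C\theta)\,m(x_k,y_k)}{\ell^2\sqrt{NN'}\,m(z_k,y_k)\,m(x_k,z_{k+1})}\le\frac{C_\delta}M.\tag{9}$$

### B. The second moment

The integral $\int\varrho^2d\pi$ involves two independent guides $\Gamma^i$ and two histories of the same $\omega'$, with original trajectories $\omega^i$ ($i=1,2$). Fix the guides and put $d_k=|\Gamma_k^1-\Gamma_k^2|$.

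Call slab $k$ *near* if $d_k\le h_k^1+h_k^2+25$. A *detour* is a maximal interval of slabs each within $P$ of a slab where $h^1+h^2>0$. We cut the time axis into three kinds of pieces:

- **(D)** detours that contain a near slab;
- **(N)** the remaining near slabs, taken one at a time;
- **(F)** maximal runs of the other slabs.

Both heights vanish in the first and last slab of every piece. Slabs $0$ and $J$ are of type N.

Fix the cutting. At a cut $k$ the state is a triple $(\eta,z^1,z^2)$, where $\eta=\omega'(k\tau)$ and the head $z^i$ is a pair of $\eta$ in $B_{\Gamma_k^i}$. For $k\le J$ each of these boxes holds at most $CM$ pairs. We bound the sum over each piece by a matrix on these triples and estimate its operator norm.

**Pieces of type F.** Undo both insertions:

$$\omega''=\omega'+\sum_{i,k}(A_k^i-\alpha_k^i-\beta_k^i).$$

The two modifications are far apart in every slab, so $\omega''$ is a legal trajectory. It agrees with $\omega^i$ in the neighborhood $B_v^+$ of every cell on or below the graph of $h^i$.

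Since $h^i$ vanishes at both ends of the piece, its restriction is the smallest good Lipschitz function for $\omega^i$ on the piece. It is therefore also the smallest for $\omega''$. Thus $\omega''$ determines both routes, the sets $\mathcal A_k^i$, and every $q_k^i$ except the last.

By Eqs. (3) and (7), $w(d\omega')\prod_kR_k^1R_k^2$ equals $w(d\omega'')$ times the probabilities of the two sequences of conditioned trials. In the last slab, drop the conditioning and use $q\ge1-2\theta$. A prescribed final head then has weight at most $\ell^{-2}/(1-2\theta)$, and the earlier trials sum to at most 1. For a piece of duration $s$, the matrix is at most

$$(1-2\theta)^{-2}\,\ell^{-4}\,e^{-sH}(\eta-z^1-z^2,\;\eta'-z'^1-z'^2).$$

The two heads together take at most $\ell^4$ values at each end. The norm is therefore at most $1+C\theta$, whatever the length of the piece.

**Pieces of type N.** Apply Eq. (9) to both histories, and delete the $j$ distinct lines among $\alpha^1,\beta^1,\alpha^2,\beta^2$.

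If $j=4$, the weights of these lines cancel the bridge denominators. This leaves

$$\frac{1+C\theta}{\ell^4}\sum_{x^i,y^i}\frac{m(x^1,y^1)\,m(x^2,y^2)}{\sqrt{N^1N^2N'^1N'^2}}\;e^{-\tau H}(\xi,\xi'),$$

where $\xi=\eta-\sum_i(z^i+x^i)$ and $\xi'=\eta'-\sum_i(z'^i+y^i)$. Given $\eta$, the point $x^i$ takes at most $N^i$ values. So the map sending $F$ to $F(\eta,z^1,z^2)/\sqrt{N^1N^2}$, viewed as a function of $(\xi,z^1,z^2,x^1,x^2)$, is a contraction. The same holds at the other end. What remains is a tensor product, of norm at most $(1+C\theta)e^{2\nu\tau}\le1+C'\theta$.

If $j\le3$, let $j_0$ and $j_1$ be the numbers of distinct initial and final heads. The initial head fixes $\alpha^i$ and the final head fixes $\beta^i$, so $j\le j_0+j_1$. For each pattern of coincidences, the matrix is at most

$$C_\delta M^{-2}\ell^{-2j}\sum e^{-\tau H}(\eta-\mathbf x,\eta'-\mathbf y).$$

Here $\mathbf x,\mathbf y$ list the endpoints of the $j$ lines, and the sum runs over those that are not heads. Each endpoint has $\ell^2$ possible positions. Given the configuration, one that is not a head has at most $CM$. Hence, by Cauchy–Schwarz,

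$$\sum_\xi\Big(\sum_{\mathbf x}F(\xi+\mathbf x,z^1,z^2)\Big)^2\le\ell^{2j}(CM)^{j-j_0}\|F\|^2,$$

and likewise at the other end. The norm is at most

$$C_\delta M^{\,j-2-(j_0+j_1)/2}\le C_\delta M^{\,j/2-2}\le C_\delta M^{-1/2}.\tag{10}$$

Every piece of type N thus has norm at most $1+C\theta$. In slabs $0$ and $J$ the two histories share a head, so only $j\le3$ occurs and Eq. (10) bounds the whole piece.

**Pieces of type D.** Suppose the piece has $n$ slabs. There are at most $9^n$ pairs of routes. One of them, say the first, has positive height in at least $n/(4P+2)$ slabs.

Each such slab $k$ is the end of a ladder of $\omega^1$ with $r_k\ge1$ bad cells, lying in the columns $[k-r_k,k+r_k]$. These cells lie in columns where $h^1>0$, so they are at least $P$ slabs from the ends of the piece. The Vitali covering lemma gives disjoint intervals of this kind with $\sum r_k\ge c_\delta n$. Let $\mathcal E$ be the event that such a family of ladders exists. By Lemma 2,

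$$\|\mathsf T[\mathcal E]\|\le2^n\sum_{r\ge c_\delta n}(C\varepsilon)^r.$$

For the second history use Eq. (9). Each $\alpha_k^2$ is fixed by the current head. Each $\beta_k^2$ has at most $CM$ choices, and the last is fixed by the final head. The sum over this history is therefore at most $C_\delta^n/M$, uniformly in $\omega'$.

For the first history, rewrite $w(d\omega')\prod_kR_k^1$ as $w(d\omega^1)$ times trial probabilities, and use $q_k\ge1/2$. The matrix is at most

$$C_\delta^n\,(M\ell^2)^{-1}\,\mathsf T[\mathcal E](\eta-z^1,\eta'-z'^1).$$

Given $\eta-z^1$, the two heads take at most $CM\ell^2$ values, and likewise at the other end. The norm is therefore at most $C_\delta^n\|\mathsf T[\mathcal E]\|\le\varepsilon_1^n$, with $\varepsilon_1=o(1)$.

### C. Long-range order

The pieces of type D determine the cutting, because the pieces of type N are then exactly the other slabs with $d_k\le25$. A piece of type D and length $n$ contains a slab with $d_k\le25+n$. We absorb the factor of each F piece into the piece before it. Apart from slabs $0$ and $J$, the sum over cuttings of the products of norms is then at most

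$$\prod_k\exp\Big(C\theta\,\mathbf 1[d_k\le25]+\sum_{n\ge\max(1,\,d_k-25)}2n\,\varepsilon_1^n\Big)\le\exp\Big(C'\theta\sum_k2^{-d_k}\Big).$$

Now $\sum_k2^{-d_k}\le2X$, where $X=\sum_{j\ge0}2^{-|S_j^1-S_j^2|}$. Condition on $S^2$ and on $S^1$ up to any time. The expected remainder of $X$ is at most $C_*=1+C\sum_{j\ge1} j^{-3/2}$. Ordering the times in $X^p$ gives $\mathbb EX^p\le p!\,C_*^p$. We fix $\theta$ so small that $\mathbb Ee^{2C'\theta X}\le2$.

The two boundary vectors are $\psi(\eta-z^1)\mathbf 1[z^1=z^2]$, and each has norm at most $\ell$. The factors $p_0$ contribute at most $4\ell^{-4}$. Slabs $0$ and $J$ contribute $C_\delta/M$. Hence $\int\varrho^2d\pi\le C_\delta/(M\ell^2)$, and Eq. (8) gives

$$G(v_*)\ge c_\delta M\ell^2.$$

Put $\Phi=\sum_xb_x^\dagger\psi$. Summing over the $(2J+1)^2\ge cL^2/\ell^2$ targets, and using positivity and translation invariance, we obtain

$$\|\Phi\|^2\ge\langle\Phi,e^{-s_*H}\Phi\rangle\ge c_\delta L^4M/\ell^2.\tag{11}$$

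Since $\|\Phi\|^2\le\sum_{x,y}\langle b_x^\dagger b_y\rangle+L^2$, this proves Theorem 1. ∎

## IV. Atomic correlations and excitations

The absence of atomic order does not require low density.

**Theorem 2.** Let $\mu<0$ and $0\le g<|\mu|-16t$, and put $\kappa=16t/(|\mu|-g)$. In every ground state, for all $s\ge0$,

$$\langle a_x^\dagger e^{-sH}a_y\rangle+\langle a_xe^{-sH}a_y^\dagger\rangle\le\frac{6\,\kappa^{|x-y|}}{1-\kappa}\,e^{-gs}.\tag{12}$$

*Proof.* By continuity we may take $s,g>0$. In the state $\psi$, both terms are nonnegative and their sum is $\langle Q_xe^{-sH}Q_y\rangle$, where $Q=a+a^\dagger$ has norm $\sqrt3$. Insert $e^{-s_0H}$ at both ends and expand.

The singly occupied points of space-time form curves. These consist of segments at fixed sites, joined by atom hops. The curve starting at $(y,0)$ ends at $(x,s)$ or at a time boundary.

Replace the singles on this curve by empty sites. This extracts a factor at most $e^{-|\mu|l}$ from each segment of duration $l$. Each hop leaves an operator of norm $2t$:

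- $t|00\rangle\langle00|+2t|20\rangle\langle02|$, if the curve keeps its time direction;
- $\sqrt2t\,(|20\rangle+|02\rangle)\langle00|$ or its adjoint, if it turns.

The two sources leave operators of norm $\sqrt3$, and the rest of the trajectory sums to contractions.

There are two initial directions. Each hop offers four neighbors and two directions. The total duration is at least $s$, so we may extract $e^{-gs}$. Integrating over the duration of each segment but the last then gives $1/(|\mu|-g)$. Curves with $r$ hops thus contribute at most $6e^{-gs}\kappa^r$, and $r\ge|x-y|$. Curves that reach a time boundary contribute $O(e^{-gs_0})$, which vanishes as $s_0\to\infty$. ∎

Equation (12) shows that every eigenstate reached by adding or removing one atom lies at least $|\mu|-16t$ above the ground state. This is a rigorous counterpart of the gapped mode found in Ref. [6].

Pairs behave differently in the region of Theorem 1. Equations (6) and (11) give $\langle\Phi,e^{-s_*H}\Phi\rangle\ge c_\delta\|\Phi\|^2$. Adding a pair therefore costs at most $C_\delta/s_*=O(1/L)$.

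## V. Conclusion

For every $t_p>U/8$ and all $V_1,V_2\ge0$, the hypotheses of Theorems 1 and 2 hold together on an open region of the $\mu$–$t$ plane next to MI-0. By Eq. (4) they also hold on one next to MI-2. In these regions pairs condense and atoms do not. This establishes the PSF predicted in Ref. [6] without approximation, and replaces its linear mean-field onset by $\nu\ln(1/\nu)$. At $t=0$, Theorem 1 gives ground-state condensation of dilute hard-core bosons on the square lattice.

The regions are narrow, and we have not made $\nu_0$ explicit. The proof does not reach intermediate fillings, the transition to the atomic superfluid, or the pair supersolid of Ref. [6].

## Appendix A: Local density bounds

We prove Lemma 1 by the usual two-dimensional combination of small boxes and a logarithmic trial factor [15].

Consider $H-u\ell^{-2}\sum_{\mathcal V}\mathcal N_v$ and $H+u\ell^{-2}\sum_{\mathcal V}N_v$ for $0\le u\le1$. By the Hellmann–Feynman theorem, it suffices to show $\langle\mathcal N_v\rangle\le C_1M$ for the first operator and $\langle N_v\rangle\ge M$ for the second. Here expectations are in a nonnegative ground state $\psi$ of the operator in question, which we call $H'$ and shift to have ground energy zero. In $H'$ the parameter $\nu$ becomes a function $\nu(x)$.

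**Upper bound.** Here $\nu(x)\le C\ell^{-2}$. Put $\phi_x=b_x\psi$, so that $\phi_x(\xi)=0$ when $x$ is occupied in $\xi$. Multiply the eigenvalue equation at the configuration $\xi+x$ by $\phi_x(\xi)$ and sum over $\xi$. Dropping the repulsion felt by the pair at $x$ gives

$$\langle\phi_x,H'\phi_x\rangle+\sum_{y\sim x}\langle\phi_x,\phi_x-\phi_y\rangle\le\nu(x)\|\phi_x\|^2+Ct .$$

The term $Ct$ accounts for atom hops at $x$, and the first term is nonnegative. Multiply by $\chi_v(x)$ and sum by parts, using $|\nabla\chi_v|\le C\chi_v/\ell$:

$$\sum_{\langle xy\rangle}\chi_v(x)\|\phi_x-\phi_y\|^2\le C\ell^{-2}\langle\mathcal N_v\rangle+Ct\ell^2.\tag{A1}$$

Tile the torus by rectangles $D$ with sides between $r$ and $2r$, where $r\le\ell$. Effective resistances in $D$ are at most $C\ln r$. So a function that vanishes somewhere in $D$ obeys $\sum_Df^2\le Cr^2M\sum_D|\nabla f|^2$.

Apply this to $x\mapsto\phi_x(\xi)$ for each $\xi$ with a pair in $D$. The sum of $\sum_D f^2$ over these $\xi$ is at least the mean number of pairs in $D$ minus 1. The left side of Eq. (A1) is therefore at least

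$$\frac c{r^2M}\Big(\langle\mathcal N_v\rangle-\frac{C\ell^2}{r^2}\Big).$$

Taking $r^2$ to be a small multiple of $\ell^2/M$ gives $\langle\mathcal N_v\rangle\le C_1M$.

**Lower bound.** Here $\nu(x)\ge(K-1)\ell^{-2}$, and the constants in this part do not depend on $K$. Choose $0\le\zeta\le1$, supported at distance at least $\ell/4$ from the complement of $B_v$, with $|\nabla\zeta|\le C/\ell$ and $\sum\zeta^2\ge c\ell^2$. Put

$$\sigma(x)=\min\Big\{1,\frac{2\ln\max(|x|,1)}M\Big\},\qquad f_\xi(x)=\zeta(x)\min_{y\text{ occupied in }\xi}\sigma(x-y),$$

where an empty minimum is 1. Then $\sigma=0$ for $|x|\le1$, $\sigma=1$ for $|x|\ge\sqrt\ell$, and $\sum|\nabla\sigma|^2\le C/M$.

Use the trial state $\Psi(\eta)=[\sum_x\psi(\eta-x)^2f_{\eta-x}(x)^2]^{1/2}$, where $x$ runs over the pairs of $\eta$. Apply Cauchy–Schwarz to each hopping term in $\langle\Psi,H'\Psi\rangle\ge0$, and use $H'\psi=0$. This gives

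$$\sum_{\xi,x}\psi(\xi)^2\nu(x)f_\xi(x)^2\le\sum_\xi\psi(\xi)^2\|\nabla f_\xi\|^2+\frac12\sum_{\xi\ne\xi'}|H'_{\xi\xi'}|\,\psi(\xi)\psi(\xi')\,\|f_\xi-f_{\xi'}\|^2 .$$

We have $\|f_\xi\|^2\ge c\ell^2-C\ell N_v$ and $\|\nabla f_\xi\|^2\le C+CN_v/M$. A pair hop has $\|f_\xi-f_{\xi'}\|^2\le C/M$, and it contributes only if the pair is in $B_v$. Atom hops contribute at most $Ct\ell^4$. Hence

$$(K-1)\Big(c-\frac{C\langle N_v\rangle}\ell\Big)\le C+\frac{C\langle N_v\rangle}M+Ct\ell^4 .$$

For a large absolute $K$ and small $\nu$, this is impossible if $\langle N_v\rangle<M$. ∎

## Appendix B: Rarity of bad cells

We prove Lemma 2. By keeping a fraction $c_\delta$ of $\mathcal B$, we may assume that its slabs are congruent modulo $2P+1$ and that boxes in the same slab are at least 25 boxes apart. Norms over disjoint time intervals multiply. It therefore suffices to treat the slab $[0,\tau]$, the window $W=[-2\ell^2,\tau+2\ell^2]$, and a separated set $\mathcal V$ of boxes.

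### 1. Random-walk estimates

Let $Y-1$ be the number of successive displacements by $\ell$ that a walk makes in the slab. The walk has diameter at most $2Y\ell$ and visits at most $CY$ of the sets $B_v^+$. The displacement times are independent and of order $\ell^2$, so $\mathbb Ee^{uY}\le C_u$ for every $u$, uniformly in $\delta\le1$.

The number of sites visited by planar simple random walk in $n$ steps, divided by $\pi n/\ln n$, tends to 1 in mean square [16]. Let $\varpi_s(x)$ be the probability that two walks at initial separation $x$ touch within time $s$. Applying this result to their difference gives, for large $s$,

$$\sum_x\varpi_s(x)\le Cs/\ln s.\tag{B1}$$

Average a trial over $z\in B_v$. By Eq. (5), $\beta$ and the time reverse of $\alpha$ have densities at most $Ce^{8/\delta}$ with respect to free walks. A free walk travels $10\ell$ within the slab with probability at most $4e^{-20/\delta}$. The bridges therefore stray too far with probability at most $Ce^{-12/\delta}$.

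In the first half of the slab, the law of $\alpha$ is at most $C_\delta\ell^{-2}\sum_zP_z$. The same holds for $\beta$ in the second half. By Eq. (B1), the two bridges touch each other with probability at most $C_\delta/M$.

### 2. Causes of failure

For fixed $v'$, let $f(x,\lambda)$ be the probability that the bridge from $x$ to a uniform point of $B_{v'}$ stays within $10\ell$ of $B_v$ and touches $\lambda$. Put $\theta'=\theta^2/250$. Consider the following events at $v$, where (c) and (d) count only lines intact on $W$.

- **(a)** The slab average of $N_v$ is below $M/2$, or that of $\mathcal N_v$ is above $2C_1M$.
- **(b)** During the slab, $B_v^+$ meets a *defect*: an atom hop, a single that rests for the whole slab, or a line that is not intact on $W$.
- **(c)** More than $\theta M/10$ lines visit both $B_v$ and its complement during the slab.
- **(d)** For some $v'$, more than $\theta'M/4$ lines $A\in\mathcal A$ satisfy $\sum_{\lambda\ne A}f(A(0),\lambda)>\theta'$; or the time reverse of this occurs.

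If none occurs, the first two conditions for a good cell hold. Moreover, for each $v'$ the failure probability averaged over $z$ is at most $4\theta'+Ce^{-12/\delta}+o(1)\le5\theta'$. There are 49 choices of $v'$, so Markov's inequality gives the third condition.

A fixed fraction of the bad boxes share the same version of the same cause, and there are at most $C^{|\mathcal V|}$ ways to choose them. It remains to show that each version, occurring at all $v\in\mathcal V$, has norm at most $o(1)^{|\mathcal V|}$.

### 3. Causes (a) and (b)

By Lemma 1 and the Feynman–Kac formula,

$$\Big\|\mathsf T\Big[\exp\Big(\ell^{-2}\!\int\sum_v(M-N_v)\,ds\Big)\Big]\Big\|\le1,$$

and the same holds with $\mathcal N_v-C_1M$ in place of $M-N_v$. Cause (a) therefore has norm at most $e^{-\delta M|\mathcal V|/2}$.

For (b), treat each kind of defect separately. Let $\#$ be the number of sets $B_v^+$ that a defect meets during the slab. For any $u>0$, the indicator of the event is at most $e^{-u|\mathcal V|}\sum\prod e^{u\#}$. The sum runs over sets of defects that each meet some $B_v^+$ with $v\in\mathcal V$.

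Remove the chosen defects, extracting their amplitudes and on-site energies and dropping their repulsion. Their endpoints and atom hops leave local matrix units, so the rest of the trajectory sums to a contraction.

Including the factor $e^{u\#}$, the defects that meet one $B_v^+$ have total weight at most

$$C_u(t\ell^4+\ell^2e^{-|\mu|\tau})=o(1).$$

Indeed, the position of a defect gives a factor $C_u\ell^2$. A resting single costs $e^{-|\mu|\tau}$. Every other defect contains an atom hop, whose time integral gives $Ct\ell^2$. The norm is thus at most $e^{(-u+o(1))|\mathcal V|}$, with $u$ arbitrarily large. This step uses $U<8t_p$, which keeps $\mu$ negative and away from zero.

### 4. An exponential moment for lines

By Lemma 1, outside an event of norm at most $2e^{-M|\mathcal V|}$, the average of $\sum_v\mathcal N_v$ is at most $2C_1M|\mathcal V|$ over both the first and the last $\ell^2$ units of time in $W$. By Markov's inequality, at the cost of a factor 4 we may fix times $s_\pm$ in these two intervals and impose

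$$\sum_v\mathcal N_v(s_\pm)\le4C_1M|\mathcal V|.\tag{B2}$$

Let $g_v\ge0$ depend on the part of a line in the slab, and vanish unless that part meets $B_v^+$. Define

$$[g_v]=\ell^{-2}\sum_x\mathbb E_x\big(g_v\,e^{4Y}\big).$$

For $\ell^2\le s\le2\ell^2$ we have $p_s(x,x')\le C\ell^{-2}e^{-|x-x'|/\ell}$. The integral of $g_v\,dm$ over lines from $(x,s_-)$ to $(y,s_+)$ is therefore at most $C[g_v]\ell^{-2}\chi_v(x)\chi_v(y)$.

Suppose $[g_v]\le\bar g$ for all $v$. Put $\mathsf b_v=\ell^{-1}\sum_x\chi_v(x)b_x$ and $\mathsf b^{\mathbf j}=\prod_v\mathsf b_v^{j_v}$. Expanding the product over intact lines and deleting the selected ones gives, entrywise,

$$\mathsf T\Big[\prod_\lambda\Big(1+\sum_vg_v(\lambda)\Big)\Big]\le\sum_{\mathbf j}\prod_v\frac{(C\bar g)^{j_v}}{j_v!}\;(\mathsf b^{\mathbf j})^\dagger e^{-(s_+-s_-)H}\,\mathsf b^{\mathbf j}.\tag{B3}$$

By Cauchy–Schwarz, $\|\mathsf b^{\mathbf j}F\|^2\le\langle F,\prod_v(C\mathcal N_v)^{j_v}F\rangle$. A second application, to the sum over $\mathbf j$, shows that under Eq. (B2) the right side has norm at most $e^{C\bar gM|\mathcal V|}$.

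We may also sum over one marked line $A_v\in\mathcal A$ in each box, and let $g_v$ depend on it. Delete the marked lines first. The right side of Eq. (B3) does not depend on them, so integrating over them adds a constant and one $\mathsf b_v$ on each side per box. By Eq. (B2) and the arithmetic-geometric mean inequality, the norm grows by at most a factor $(CM)^{|\mathcal V|}$.

Finally, if $0\le f_v\le1$ vanishes unless the line meets $B_v^+$, then

$$e^{u\sum_vf_v}\le1+\sum_vg_v,\qquad g_v=uf_v+C_uf_v^2e^{C_uY}.\tag{B4}$$

### 5. Causes (c) and (d)

For (c), let $f_v$ indicate a crossing of the boundary of $B_v$, and take $u=1$. A path of diameter $d$ has at most $Cd(\ell+d)$ translates that cross, and $\mathbb Ed^2\le C\tau$. Thus $\bar g\le C\sqrt\delta$. The norm is at most $\exp[-(\theta/10-C\sqrt\delta)M|\mathcal V|]$, which suffices for small $\delta$.

For (d), mark a line $A_v$ in each box and take $f_v=f(A_v(0),\cdot)$. Marked lines of other boxes do not meet $B_v^+$, so they do not contribute to $f_v$. We claim that, uniformly in $A_v(0)$,

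$$[f_v]\le C\delta/M,\qquad[f_v^2e^{C_uY}]=o(1)/M.\tag{B5}$$

For the first bound, the number of translates of $\lambda$ that touch $\beta$ is at most nine times the number of sites visited by $\beta-\lambda$. For free walks this number, multiplied by $(\ln\tau)/\tau$, converges in mean square to an absolute constant [16]. The bounded density of $\beta$ does not change the limit. Hence $C$ is independent of $\delta$.

For the second bound, $f_v^2$ is at most $C_\delta$ times the probability that $\lambda$ touches two independent free walks $X^1,X^2$ started at $A_v(0)$. By symmetry, suppose it touches $X^1$ first, at time $s$. Sum over the starting point of $\lambda$, and put $s_1=\tau M^{-1/2}$.

- By Eq. (B1), times $s\le s_1$ contribute at most $Cs_1/M$.
- Later times have total weight at most $C\tau/M$. For these, $X^2(s)$ is independent of $\lambda$ and $X^1$ given $s$, with point probabilities at most $C/s_1$. By Eq. (B1) again, a subsequent contact with $X^2$ has probability at most $C\tau/(s_1M)$.

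Thus $\ell^{-2}\sum_x\mathbb E_xf_v^2\le C_\delta M^{-3/2}$. Hölder's inequality with exponents $4/3$ and $4$ gives $[f_v^2e^{C_uY}]=O(M^{-9/8})$, which proves Eq. (B5).

On event (d), at least $(\theta'M/4)^{|\mathcal V|}$ markings have $\sum_\lambda f_v(\lambda)>\theta'$ for all $v$, the sum being over unmarked lines. The marked version of Eq. (B3), together with Eqs. (B4) and (B5), bounds the norm by

$$\Big[\frac C{\theta'}\exp\big(-u\theta'+Cu\delta+o(1)\big)\Big]^{|\mathcal V|}.$$

Choose $\delta$ with $C\delta\le\theta'/2$. Since $u$ is arbitrary, this is $o(1)^{|\mathcal V|}$. The time-reversed event is treated in the same way, and Lemma 2 follows. ∎

## References

1. A. J. Daley, J. M. Taylor, S. Diehl, M. Baranov, and P. Zoller, Phys. Rev. Lett. **102**, 040402 (2009).
2. X. F. Zhou, Y. S. Zhang, and G. C. Guo, Phys. Rev. A **80**, 013605 (2009).
3. K. P. Schmidt, J. Dorier, A. Läuchli, and F. Mila, arXiv:cond-mat/0607618.
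4. L. Bonnes and S. Wessel, Phys. Rev. Lett. **106**, 185302 (2011).
5. W. Zhang, R. Yin, and Y. Wang, Phys. Rev. B **88**, 174515 (2013).
6. M. Malakar, S. Sinha, and S. Sinha, arXiv:2305.15307.
7. T. Kennedy, E. H. Lieb, and B. S. Shastry, Phys. Rev. Lett. **61**, 2582 (1988); K. Kubo and T. Kishi, *ibid.* **61**, 2585 (1988).
8. OpenAI, *Ground-state condensation in the dilute hard-sphere gas*, preprint, github.com/openai/math (2026).
9. A. Mishra and A. Senthilkumar, arXiv:2612.23527.
10. I. Benjamini, R. Pemantle, and Y. Peres, Ann. Probab. **26**, 1198 (1998); arXiv:math/9701227.
11. E. Abbe, L. Massoulié, A. Montanari, A. Sly, and N. Srivastava, Math. Stat. Learn. **1**, 227 (2018); C. Garban and T. Spencer, arXiv:2109.01617.
12. M. Schick, Phys. Rev. A **3**, 1067 (1971); D. S. Fisher and P. C. Hohenberg, Phys. Rev. B **37**, 4936 (1988).
13. M. Boninsegni, N. Prokof'ev, and B. Svistunov, Phys. Rev. Lett. **96**, 070601 (2006).
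14. N. Dirr, P. W. Dondl, G. R. Grimmett, A. E. Holroyd, and M. Scheutzow, Electron. Commun. Probab. **15**, 14 (2010).
15. E. H. Lieb and J. Yngvason, J. Stat. Phys. **103**, 509 (2001).
16. A. Dvoretzky and P. Erdős, in *Proceedings of the Second Berkeley Symposium on Mathematical Statistics and Probability* (1951), p. 353.
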